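\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,latexsym}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\W}{{\mathbb W}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\rb}{{\mathrm b}}
\newcommand{\1}{{\mathbf 1}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pf}{\noindent{\bf Proof\,\,}}
\newcommand{\eop}{\hfill$\Box$\medskip}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{rem}{Remark}
\newtheorem{ass}{Assumption}
\numberwithin{equation}{section}

\begin{document}
\title{Bounded Wiener Densities for Airy Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the KPZ fixed point at time one, started from a deterministic profile lying below $A+\theta x^2$ with $\theta<3/4$. We prove that its increments on a compact interval have a bounded and continuous density with respect to Wiener measure, and we express this density through a Fredholm minor. This proves Hammond's $L^p$ conjecture for the KPZ fixed point, with $p=\infty$, and covers the Airy$_1$ and Airy$_{2\to1}$ processes. We also strengthen local convergence to Brownian motion to a first order expansion of the density, which gives the rate in total variation. The constant $3/4$ cannot be increased.
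\end{abstract}

\section{Introduction and Main Results}

Each initial profile of a growth model in the KPZ class gives rise to an Airy process, namely the KPZ fixed point \cite{MQR} at time one. Pimentel \cite[Theorem 1]{Pi} showed, by coupling last-passage percolation with its equilibrium versions, that these processes converge weakly to Brownian motion when they are magnified around a point. Related local limits appear in \cite{CP,Hag,MQR,QR1}. In this article we compare the two laws on a fixed interval, at the level of densities, and obtain the local limit with its error term.

For the Airy$_2$ process such a comparison is known through the Brownian Gibbs property. The density with respect to Wiener measure exists \cite{CH}, belongs to every $L^p$ with $p<\infty$ \cite{CHH}, and is bounded \cite{Da}. For general profiles of at most linear growth, Hammond \cite{Ham} obtained a comparison on random subintervals. He conjectured that on the whole interval there is a density lying in every $L^p$, $p<\infty$ \cite[Conjecture 1.3]{Ham}. Sarkar and Vir\'ag \cite{SV} proved that the density exists. The best quantitative result we know of is due to Tassopoulos and Sarkar \cite{TS1}: an event of Wiener measure $\eta$ has probability at most $C\exp(-d\log^r(1/\eta))$ for some $r\in(0,1)$, and the relative entropy is finite. They also proved mutual absolute continuity \cite{TS2}. These results give no $L^p$ bound with $p>1$, even for the flat profile. We prove that the probability is at most $C\eta$.

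The proof starts from the determinantal formula of Matetski, Quastel and Remenik \cite{MQR}. A path switching argument turns that formula into an expression for the density as a Fredholm minor on path space. The series for this minor has large cancellations along low paths. We control them with a bound on the resolvent of the one-point kernel, which we derive from the FKG inequality by analytic continuation.

\subsection{Densities and local fluctuations}

Let $\cS$ be the Airy sheet \cite{DOV}, normalized so that $\cS(x,y)+(x-y)^2$ is a stationary Airy$_2$ process in each variable. A \emph{profile} is an upper semicontinuous function $\rb:\R\to[-\infty,\infty)$ which is not identically $-\infty$. It is \emph{supported} in a set if it equals $-\infty$ outside that set. Its Airy process and the increments of that process are
$$h^\rb(y):=\sup_{x\in\R}\{\rb(x)+\cS(x,y)\}\,,\qquad \Delta^\rb(y):=h^\rb(y)-h^\rb(0)\,.$$

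All Brownian motions have diffusion coefficient $2$. For $J=[y_0,y_1]$ with $y_0<y_1$, give $C(J)$ the supremum norm. Let $\W_J$ be the law of Brownian motion on $J$ started from $0$, and write $\W=\W_{[0,1]}$. Let $\mu_J$ be the $\sigma$-finite law of Brownian motion on $J$ started from Lebesgue measure. We write $a_\pm=\max\{\pm a,0\}$.

\begin{ass}\label{growth}
For some $A\geq1$ and $\theta\in[0,3/4)$,
$$\rb(x)\leq A+\theta x^2\ \mbox{ for all }x\in\R\,,\qquad\mbox{and}\qquad\max_{|x|\leq A}\rb(x)\geq-A\,.$$
\end{ass}

The second condition holds for every profile once $A$ is large. It only serves to make the constants uniform.

\begin{thm}\label{main}
Let $\rb$ satisfy Assumption \ref{growth} and let $J=[y_0,y_1]\subseteq[-L,L]$. There are $C,\kappa>0$, depending only on $A,\theta,L$, for which the following holds. The law of $h^\rb|_J$ has a continuous density $\rho_J$ with respect to $\mu_J$, given by \eqref{minor} below, and
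\begin{equation}\label{rhobound}
\rho_J(f)\leq C\exp\Big(-\kappa\big[(\min f)_-^3+f(y_0)_+^{3/2}+f(y_1)_+^{3/2}\big]\Big)\,.
\end{equation}
The law of $h^\rb|_J-h^\rb(y_0)$ has a continuous density $D_J$ with respect to $\W_J$, and
\begin{equation}\label{Dbound}
D_J(g)\leq C\exp\Big(-\kappa\big[(g(y_0)-\min g)^{3/2}+(g(y_1)-\min g)^{3/2}\big]\Big)\leq C\,.
\end{equation}
\end{thm}

The next result sharpens the local limit of \cite{Pi}. For $\epsilon\in(0,1]$ and $x\in[0,1]$, put $\Delta^{\rb,\epsilon}(x):=\epsilon^{-1/2}\Delta^\rb(\epsilon x)$.

\begin{thm}\label{local}
Under Assumption \ref{growth}, the limit $\beta:=\lim_{\epsilon\downarrow0}\E\Delta^\rb(\epsilon)/(2\epsilon)$ exists. The density $D^\epsilon$ of $\Delta^{\rb,\epsilon}$ with respect to $\W$ satisfies
\begin{equation}\label{expansion}
\big|D^\epsilon(g)-1-\beta\epsilon^{1/2}g(1)\big|\leq C\epsilon\,(1+\|g\|_\infty)^2
\end{equation}
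for all $g\in C([0,1])$ with $g(0)=0$, where $C=C(A,\theta)$. In particular,
$$\sup_E\big|\P(\Delta^{\rb,\epsilon}\in E)-\W(E)\big|=|\beta|\sqrt{\epsilon/\pi}+O(\epsilon)\,.$$
\end{thm}

The growth condition in Theorem \ref{main} is optimal, apart from the case $\theta=3/4$, which we leave open.

\begin{thm}\label{sharp}
{\rm(a)} For every $\theta>3/4$ there is a profile with $\rb(x)\leq\theta x^2$ such that the density of $\Delta^\rb|_{[0,1]}$ with respect to $\W$ is not essentially bounded.

{\rm(b)} There is a profile with $\rb(x)\leq x^2-|x|^{5/4}$ for which this density belongs to no $L^p(\W)$ with $p>1$.
\end{thm}

\begin{rem}
The profile in {\rm(b)} is finitary in the sense of \cite{SV}, that is, $(\rb(x)-x^2)/|x|\to-\infty$. So the $L^p$ conjecture holds for Hammond's class of profiles, while its extension to all finitary profiles, considered in \cite{SV,TS1}, is false.
\end{rem}

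\subsection{Examples of initial profiles}

\subsubsection{Narrow Wedge Profile}
The narrow wedge at $x$ with height $a$ is the profile equal to $a$ at $x$ and to $-\infty$ elsewhere. It produces a parabolic Airy$_2$ process, for which boundedness of the density, with sharper asymptotics, is due to Dauvergne \cite{Da}. Here $\beta=x$, so the order $\epsilon^{1/2}$ in Theorem \ref{local} is attained when $x\neq0$.

\subsubsection{Flat Profile}
The profile $\rb\equiv0$ produces the Airy$_1$ process, up to scaling constants. By Theorem \ref{main} its increments have a bounded Wiener density. Stationarity gives $\beta=0$, so the local limit holds with total variation error $O(\epsilon)$.

\subsubsection{Mixed Profiles}
Theorems \ref{main} and \ref{local} apply to the wedge to flat profile, and thus to the Airy$_{2\to1}$ process. The two other mixed profiles in \cite{Pi} are Brownian on a half-line, and satisfy Assumption \ref{growth} with a random $A$. For them the theorems hold conditionally on the profile. Bounded convergence then gives the local limit in total variation. We do not claim a rate or a bounded density after averaging over a random profile.

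\section{Fredholm Minors and Brownian Comparison}\label{sec2}

Unless stated otherwise, $\rb$ satisfies Assumption \ref{growth}, $L\geq1$, and $C,\kappa$ are positive constants which depend only on $A,\theta,L$ and may change from line to line. Every compactly supported profile satisfies the assumption for some $A$. We write $P_t$ for the heat semigroup $e^{t\partial^2}$ and for its kernel.

\subsection{The kernel}

For $y\in\R$ and $z\in\mathbb C$, let
$$S_y(z):=e^{2y^3/3-zy}\Ai(y^2-z)=\frac1{2\pi i}\int_{\Re\zeta=\sigma}e^{\zeta^3/3+y\zeta^2+z\zeta}\,d\zeta\qquad(\sigma>-y)\,.$$
Taking absolute values in the integral gives
\begin{equation}\label{contour}
|S_y(z)|\leq\frac1{\sqrt{4\pi(\sigma+y)}}\exp\Big(\frac{\sigma^3}3+y\sigma^2+\sigma\Re z+\frac{(\Im z)^2}{4(\sigma+y)}\Big)\,.
\end{equation}
We also use the standard identities
\begin{equation}\label{group}
P_tS_y=S_{y+t}\,,\qquad\int_\R S_y(z-u)S_{y'}(z'-u)\,du=P_{y+y'}(z,z')\quad(y+y'>0)\,.
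\end{equation}
For a Brownian motion $B$ started from $z$, let $\tau^\pm:=\inf\{s\geq0:B(s)\leq\rb(\pm s)\}$. Define
$$T^0_y(z,u):=S_y(z-u)\,,\qquad T^\pm_y(z,u):=\E_z\big[S_{y-\tau^\pm}(B(\tau^\pm)-u)\,;\,\tau^\pm<\infty\big]\,,$$
and
\begin{equation}\label{kernel}
K_{y,y'}:=(T^-_{-y})^*T^0_{y'}+(T^0_{-y})^*T^+_{y'}-(T^-_{-y})^*T^+_{y'}\,,\qquad K:=K_{0,0}\,.
\end{equation}
Here $T^*T'$ denotes the kernel $\int_\R T(z,u)T'(z,v)\,dz$. Reflecting $\rb$ transposes $K$.

We rely on four known facts.
\begin{itemize}
\item[(F1)] The sheet $\cS$ is continuous, and its law is invariant under $(x,y)\mapsto(x+a,y+a)$. Almost surely $\cS(x,y)+(x-y)^2=o(|x|)$ as $|x|\to\infty$, locally uniformly in $y$ \cite{DOV}. In particular $h^\rb$ is finite and continuous for all the profiles we use.

\item[(F2)] $\log\P(\cS(0,0)\leq-s)\sim-s^3/12$ as $s\to\infty$; see \cite{RRV}.

\item[(F3)] For any two profiles, the events $\{h^{\rb_1}(0)\leq c\}$ and $\{h^{\rb_2}(0)\leq c\}$ are nonnegatively correlated. Indeed, the finite-dimensional marginals of $\cS(\cdot,0)$ are limits of last-passage times \cite{Jo}, which are increasing functions of independent weights. These marginals are therefore associated \cite{EPW}. By continuity of $\cS$, each of the two events is a countable intersection of events $\{\cS(x,0)\leq a\}$.

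\item[(F4)] If $\rb$ has compact support and $t_1<\dots<t_k$, then
\begin{equation}\label{MQR}
\P\big(h^\rb(t_i)\leq c_i\,,\ i\leq k\big)=\det\Big(I-\big[K_{t_i,t_j}-\1_{i<j}P_{t_j-t_i}\big]_{i,j}\Big)_{\oplus_iL^2(c_i,\infty)}\,.
\end{equation}
Both parts of the kernel are trace class after a conjugation by multiplication operators. This is the formula of \cite{MQR}, with the kernel written as in \cite[Section 1.1]{QR3}. The process of \cite{MQR} is identified with $h^\rb$ in \cite{NQR}.
\end{itemize}

For $r\geq A$, let $K^{(r)}_{y,y'}$ be the kernel of the profile which equals $\rb$ on $[-r,r]$ and $-\infty$ elsewhere.

\begin{lem}\label{bounds}
There is a weight of the form
$$w(u)=\exp\big(-\kappa(\Re u)_+^{3/2}+C(\Re u)_-^{3/2}+C|\Im u|^{3/2}\big)$$
such that, for $|y|,|y'|\leq L$ and $r\geq A$:
\begin{itemize}
\item[\rm(a)] $K_{y,y'}(u,v)$ is entire in $(u,v)$, and $|K_{y,y'}(u,v)|\leq Cw(u)w(v)$;
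\item[\rm(b)] $|K_{y,y'}(u,v)-K^{(r)}_{y,y'}(u,v)|\leq Ce^{-\kappa r^3}w(u)w(v)$;
\item[\rm(c)] $|K^{(r)}_{0,0}(u,v)|\leq C(1+w(u))e^{3r|v|}$ for $u\in\R$ and $v\leq0$.
\end{itemize}
The bounds {\rm(a)} and {\rm(c)} remain valid with absolute values inside the defining integrals and expectations.
\end{lem}

\pf Take $\sigma=3t/2+\eta$ in \eqref{contour}. If $\sigma-t\geq1$ and $z$ is real, then
\begin{equation}\label{square}
|S_{-t}(z-u)|\leq\exp\Big(\sigma\Big(\frac{\eta^2}3-X\Big)+\frac{(\Im u)^2}{4(\sigma-t)}\Big)\,,\qquad X:=\frac34t^2-z+\Re u\,.
\end{equation}
Let $\tau=\tau^\pm<\infty$, and apply this with $t=\tau-y$ and with $B(\tau)$ in place of $z$. Set
$$U:=\tau^2+|B(\tau)|+(\Re u)_+\,,\qquad N:=1+(\Re u)_-+|\Im u|\,.$$
Upper semicontinuity gives $B(\tau)\leq A+\theta\tau^2$. Since $\theta<3/4$, there is $\delta=\delta(\theta)>0$ such that $X\geq2\delta U-CN$. Choose $\eta=2L+\sqrt{\delta U}+\sqrt N$. Then
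$$\eta^2/3-X\leq CN-\delta U\,,\qquad\sqrt{\delta U}\leq\sigma\leq C(\sqrt U+\sqrt N)\,,\qquad\sigma-t\geq\sqrt N\,.$$
By Young's inequality, the exponent in \eqref{square} is at most $CN^{3/2}-\kappa U^{3/2}$.

A Brownian motion started from $z$ stays within $|z|/2$ of $z$ until time $\sqrt{|z|}$, except with probability at most $2e^{-|z|^{3/2}/16}$. When it does so, $\tau^2+|B(\tau)|\geq|z|/2$. Hence, for a suitable $w$ and some $\kappa_1>0$,
\begin{equation}\label{Tpm}
|T_y^\pm(z,u)|\leq Cw(u)e^{-\kappa_1|z|^{3/2}}\,.
\end{equation}
The contribution of $\{\tau>r\}$ obeys the same bound with an extra factor $e^{-\kappa r^3}$. This contribution is exactly what is lost by truncating $\rb$.

For $T^0_y$, use \eqref{square} with $t=-y$ and $\eta=2L+\alpha\sqrt V+\sqrt N$, where $V=(\Re u)_+$ and $\alpha\in(0,1/2]$. The exponent is at most
$$(\alpha\sqrt V+C\sqrt N)(CN+|z|)-\frac\alpha2V^{3/2}\leq-\frac\alpha4V^{3/2}+C\alpha|z|^{3/2}+C_\alpha N^{3/2}\,,$$
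with $C$ independent of $\alpha$. Fix $\alpha$ so that $C\alpha\leq\kappa_1/2$, and adjust $w$. Integration in $z$ now gives (a) and (b).

For (c), take $t=\tau\leq r$ and $\eta=1$, so that $1\leq\sigma\leq3r$. For $v\leq0$ we get
$$|S_{-\tau}(B(\tau)-v)|\leq C\exp\big(3r|v|-\delta(\tau^2+|B(\tau)|)\big)\,.$$
So the truncated profile has $|T_0^+(z,v)|\leq Ce^{3r|v|-\kappa|z|}$. Combine this with \eqref{Tpm} and with the bound $|T_0^0|\leq1$ for real arguments. \eop

We fix this $w$. For $m\geq1$, $c\geq-m$ and $\zeta\in\mathbb C$ it satisfies
\begin{equation}\label{wshift}
w(c+\zeta)\leq\exp\big(Cm^{3/2}+C|\zeta|^{3/2}\big)\,.
\end{equation}
By \eqref{group} and Fubini's theorem,
\begin{equation}\label{heat}
P_tK_{y,y'}=K_{y-t,y'}\,,\qquad K_{y,y'}P_t=K_{y,y'+t}\,.
\end{equation}

\subsection{A formula for the density}

Fix $J=[y_0,y_1]\subseteq[-L,L]$, and write $\mu=\mu_J$ and $h=h^\rb|_J$. For $\omega,\omega'\in C(J)$ define
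$$\KK(\omega,\omega'):=K_{y_1,y_0}\big(\omega(y_1),\omega'(y_0)\big)\,,\qquad\Phi_n:=\det\big[\KK(\omega_i,\omega_j)\big]_{i,j=1}^n\,.$$
Hadamard's inequality gives
\begin{equation}\label{hadamard}
|\Phi_n|\leq C^nn^{n/2}\prod_{i=1}^nw(\omega_i(y_0))\,w(\omega_i(y_1))\,.
\end{equation}
By the reflection principle,
\begin{equation}\label{reflection}
\mu\big(\omega\mbox{ visits }c,\ \omega(y_1)-c\in d\xi,\ \omega(y_0)-c\in d\xi'\big)=P_{|J|}(0,|\xi|+|\xi'|)\,d\xi\,d\xi'\,.
\end{equation}
Together with the decay of $w$ at $+\infty$, this shows that $w(\omega(y_0))w(\omega(y_1))$ is $\mu$-integrable on $\{\max\omega\geq c\}$ for every $c$. Thus \eqref{hadamard} provides absolute and dominated convergence for the series in this subsection.

The first lemma is a form of the known path-integral formulas \cite{BCR,CQR,MQR}.

\begin{lem}\label{pathint}
For $g\in C(J)$,
$$\P(h\leq g)=\sum_{n\geq0}\frac{(-1)^n}{n!}\int\prod_{i=1}^n\big(1-\1\{\omega_i\leq g\}\big)\,\Phi_n\,d\mu^{\otimes n}\,.$$
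\end{lem}

\pf Suppose first that $\rb$ has compact support, and impose the constraint only at points $t_1<\dots<t_k$ of $J$. Write the operator in \eqref{MQR} as $I+V-\mathbf K$, where $V$ consists of the heat kernels. Since $V$ is nilpotent, the determinant equals $\det(I-(I+V)^{-1}\mathbf K)$.

Let $\chi_i$ be the indicator of $(g(t_i),\infty)$, and put
$$H:=\sum_{i,j}P_{t_i-y_0}\,\chi_i\big[(I+V)^{-1}\big]_{ij}\chi_j\,P_{y_1-t_j}\,.$$
Expand $(I+V)^{-1}=\sum_l(-V)^l$. By inclusion-exclusion, $H(u,v)$ is the density of $(\omega(y_0),\omega(y_1))$ under the restriction of $\mu$ to $\Omega_g:=\{\omega(t_i)>g(t_i)\mbox{ for some }i\}$. By \eqref{heat}, $K_{t_i,t_j}=P_{y_1-t_i}K_{y_1,y_0}P_{t_j-y_0}$. Hence, for $n\geq1$,
$$\tr\big((I+V)^{-1}\mathbf K\big)^n=\int_{\Omega_g^n}\KK(\omega_1,\omega_2)\cdots\KK(\omega_n,\omega_1)\,d\mu^{\otimes n}\,.$$
So $\det(I-\zeta(I+V)^{-1}\mathbf K)$ and the Fredholm series of $\zeta\KK$ on $\Omega_g$ agree for small $\zeta$. Both are entire, so they agree at $\zeta=1$.

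Now let the finite set increase to a dense subset of $J$. Finally, remove the assumption of compact support by truncating $\rb$ and using Lemma \ref{bounds}(b). \eop

\begin{lem}\label{density}
Let $H_f:=\{\omega:\max(\omega-f)\geq0\}$. With the convention $\omega_0=f$, the function
\begin{equation}\label{minor}
\rho_J(f):=\sum_{n\geq0}\frac{(-1)^n}{n!}\int_{H_f^n}\det\big[\KK(\omega_i,\omega_j)\big]_{i,j=0}^n\,\mu(d\omega_1)\cdots\mu(d\omega_n)
\end{equation}
is continuous and nonnegative, and it is the density of $h$ with respect to $\mu$.
\end{lem}

\pf Fix $m>0$ and let $\Omega=\{\max\omega>-m\}$. For $I\subseteq\{1,\dots,n\}$, let $\omega_I$ be the pointwise maximum of the constant $-m$ and the paths $\omega_i$, $i\in I$. Define signed measures on $C(J)$ by
$$\nu_n(E):=\frac{(-1)^n}{n!}\sum_I(-1)^{|I|}\int_{\Omega^n}\1\{\omega_I\in E\}\,\Phi_n\,d\mu^{\otimes n}\,.$$
Their total variations are summable by \eqref{hadamard}. The measure $\sum_{n\geq0}\nu_n$ agrees with the law of $h\vee(-m)$ on every set $\{f\leq g\}$, $g\in C(J)$. For $g\geq-m$ this is Lemma \ref{pathint}, and otherwise both measures give zero. These sets form a $\pi$-system which generates the Borel $\sigma$-field and contains a sequence increasing to $C(J)$. So the two measures coincide. In particular,
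$$\P(h\in E)=\sum_{n\geq1}\nu_n(E)\qquad\mbox{for Borel }E\subseteq\{\min f>-m\}\,.$$

Fix such an $E$. To compute $\nu_n(E)$, first multiply $\Phi_n$ by the indicator that all $2n$ endpoints lie in $[-M,M]$. The product is integrable on all of $C(J)^n$, and it changes sign when two terminal points are exchanged. If $\omega_j\notin\Omega$, the terms $I$ and $I\cup\{j\}$, for $j\notin I$, cancel. We may therefore integrate over $C(J)^n$ instead of $\Omega^n$. The term $I=\emptyset$ vanishes.

For $I\neq\emptyset$ we use the switching argument of Karlin and McGregor \cite{KM}. Let $i\in I$ label the path with the highest starting point. If $\omega_i$ meets another path with label in $I$, exchange the two paths after the first such meeting. This map is defined almost everywhere on the set where a meeting occurs. It is an involution, and it preserves $\mu^{\otimes n}$ by the strong Markov property. It leaves $\omega_I$ unchanged and reverses the sign of the integrand. That set thus contributes zero, and $\1\{\omega_I\in E\}$ may be replaced by
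$$\sum_{i\in I}\1\{\omega_i\in E\}\prod_{j\in I\setminus\{i\}}\1\{\omega_j<\omega_i\mbox{ on }J\}\,.$$
Sum over $I$, use symmetry in the labels, and let $M\to\infty$. The result is
$$\nu_n(E)=\frac{(-1)^{n-1}}{(n-1)!}\int\1\{\omega_1\in E\}\prod_{j=2}^n\1\{\omega_j\in H_{\omega_1}\}\,\Phi_n\,d\mu^{\otimes n}\,.$$
Since $m$ is arbitrary, $\rho_J$ is the density of $h$.

For each $f$, the set $\{\max(\omega-f)=0\}$ is $\mu$-null: given the increments of $\omega$, it determines the starting point. Dominated convergence now shows that $\rho_J$ is continuous. It is nonnegative everywhere because $\mu$ has full support. \eop

\subsection{Bounding the density}

For $c\in\R$, write $\chi$ for the indicator of $(c,\infty)$, and put $m:=1+c_-$. By (F4) and Lemma \ref{bounds}(b),
$$F(c):=\P(h^\rb(0)\leq c)=\det(I-\chi K\chi)\,.$$
The operator $\chi K\chi$ is trace class, since $K$ and its derivatives decay rapidly on $[c,\infty)^2$. Shifting the variables by $c$ in the Fredholm series shows that $F$ extends to an entire function. A distribution function with this property has no real zero, so $I-\chi K\chi$ is invertible. By (F2) and the second part of Assumption \ref{growth},
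\begin{equation}\label{lowertail}
F(c)\leq Ce^{-m^3/20}\,.
\end{equation}
The following estimate is the main step. It is proved in Section \ref{check}.

\begin{prop}\label{resolvent}
For every $c\in\R$, the norm of $(I-\chi K\chi)^{-1}$ on $L^2(c,\infty)$ is at most $e^{Cm^{3/2}}$.
\end{prop}

Define the resolvent kernels
$$R_c^{y,y'}:=K_{y,y'}+K_{y,0}\,\chi(I-\chi K\chi)^{-1}\chi\,K_{0,y'}\,,\qquad R_c:=R_c^{0,0}\,.$$
They are entire in both variables. For $|y|,|y'|\leq L$, Proposition \ref{resolvent} gives
\begin{equation}\label{Rbound}
|R_c^{y,y'}(u,v)|\leq e^{Cm^{3/2}}w(u)w(v)\,.
\end{equation}

\begin{lem}\label{factor}
Suppose that $0\in J$ and $f(0)=c$. Put $E_f:=H_f\cap\{\omega(0)<c\}$ and $\omega_0=f$. Then
\begin{equation}\label{series}
\rho_J(f)=F(c)\sum_{n\geq0}\frac{(-1)^n}{n!}\int_{E_f^n}\det\big[R_c^{y_1,y_0}(\omega_i(y_1),\omega_j(y_0))\big]_{i,j=0}^n\,d\mu^{\otimes n}\,.
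\end{equation}
\end{lem}

\pf In \eqref{minor}, split $H_f$ into $E_f$ and $\{\omega(0)\geq c\}$. The terms with $n$ paths in the first set and $k$ in the second have total coefficient $(-1)^{n+k}/(n!\,k!)$.

Under $\mu$, the value $z=\omega(0)$ is Lebesgue distributed. Given $z$, the two sides of $\omega$ are independent Brownian motions. By \eqref{heat}, integrating out a path of the second set replaces both of its endpoints in the determinant by the point $z$ at time $0$, with $z$ integrated over $(c,\infty)$. The sum over $k$ is therefore a Fredholm minor of order $n+1$ for $K$ on $(c,\infty)$. By the classical identity for such minors, it equals $F(c)$ times the determinant of the resolvent kernel. \eop

Next we use the classical observation that analyticity forces large determinants to be small.

\begin{lem}\label{schwarz}
For real $u_0,v_0,\dots,u_n,v_n$ and $s\geq1$,
\begin{multline}\label{detbound}
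\Big|\det\big[R_c^{y_1,y_0}(u_i,v_j)\big]_{i,j=0}^n\Big|\leq(n+1)!\,e^{C(n+1)m^{3/2}}\,w(v_0)\,w(u_0)\,s^{-n(n-1)/2}\\
\times\prod_{i=1}^n\exp\big(C(s|u_i-c|)^{3/2}+C|v_i-c|^{3/2}\big)\,,
\end{multline}
with $C$ independent of $s$. The bound also holds with $w(u_0)s^{-n(n-1)/2}$ replaced by $\exp(C(s|u_0-c|)^{3/2})\,s^{-n(n+1)/2}$.
\end{lem}

\pf Replace $u_i$ by $c+\zeta(u_i-c)$ for $1\leq i\leq n$, and expand these rows in powers of $\zeta$. Two rows carrying the same power are proportional. So the determinant is an entire function of $\zeta$ which vanishes at $0$ to order at least $n(n-1)/2$. By the maximum principle, its modulus at $1$ is at most $s^{-n(n-1)/2}$ times its maximum on $|\zeta|=s$. Bound this maximum term by term, using \eqref{Rbound} and \eqref{wshift}. For the second statement, treat row $0$ in the same way. \eop

\noindent{\bf Proof of Theorem \ref{main}.\,}
Fix $f\in C(J)$. We may assume that $0\in J$ and that $c:=f(0)=\min f$. Indeed, a translation by at most $L$ preserves Assumption \ref{growth}, with new parameters depending only on $A,\theta,L$, and moves $J$ into $[-2L,2L]$. By (F1) and the uniqueness of continuous densities, it also translates $\rho_J$.

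Every path in $E_f$ now visits the level $c$. By \eqref{reflection},
\begin{equation}\label{mass}
\int_{E_f}\exp\big(C(s|\omega(y_1)-c|)^{3/2}+C|\omega(y_0)-c|^{3/2}\big)\,d\mu\leq C_s|J|^{1/2}\,,
\end{equation}
where $C_s$ may also depend on $s$. Lemmas \ref{factor} and \ref{schwarz} give
$$\rho_J(f)\leq F(c)\,w(f(y_0))\,w(f(y_1))\,\Sigma\,,\qquad\Sigma:=\sum_{n\geq0}(n+1)\,C_s^n\,e^{C(n+1)m^{3/2}}s^{-n(n-1)/2}\,.$$
For $s>1$ we have $Cnm^{3/2}\leq\frac14n^2\log s+C^2m^3/\log s$. Fixing $s$ large enough, we obtain
\begin{equation}\label{Sigma}
\Sigma\leq Ce^{m^3/40}\,.
\end{equation}
Also $w(f(y_i))\leq\exp(Cm^{3/2}-\kappa f(y_i)_+^{3/2})$. Together with \eqref{lowertail}, this proves \eqref{rhobound}.

The increments have density $D_J(g)=\int_\R\rho_J(g-\min g+c)\,dc$. Put $d_i=g(y_i)-\min g\geq0$. Both $d_i$ and $|c|$ are at most $(c+d_i)_++c_-$. By \eqref{rhobound}, the integrand is therefore at most $C\exp(-\kappa[|c|^{3/2}+d_0^{3/2}+d_1^{3/2}])$. This gives \eqref{Dbound}, and continuity follows by dominated convergence. \eop

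\noindent{\bf Proof of Theorem \ref{local}.\,}
Take $J=[0,\epsilon]$ and $f_c(y)=c+\epsilon^{1/2}g(y/\epsilon)$, so that $D^\epsilon(g)=\int\rho_J(f_c)\,dc$. Put $\delta=\epsilon^{1/2}(1+\|g\|_\infty)$, and suppose first that $\delta\leq1$.

For a path $\omega$, let $Y=\epsilon^{-1/2}\max|\omega-\omega(0)|$. Given $\omega(0)$, this variable has a fixed law with Gaussian tails. On $E_{f_c}$ we have
$$0<c-\omega(0)\leq\delta(1+Y)\,,\qquad|\omega(\epsilon)-c|\leq\delta(1+2Y)\,.$$
So the integral in \eqref{mass}, with $s/\delta$ in place of $s$, is at most $C_s\delta$. Apply the second form of Lemma \ref{schwarz} with $s/\delta$, noting that $|f_c(\epsilon)-c|\leq\delta$. The $n$th term of \eqref{series} acquires a factor $\delta^{n+n(n+1)/2}$. By the estimate \eqref{Sigma}, the terms with $n\geq1$ contribute at most $C\delta^2F(c)w(c)e^{m^3/40}$ in absolute value. The integral of this bound over $c$ is at most $C\delta^2$.

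Consider the term $n=0$. For $0\leq y\leq1$, Cauchy's estimates and \eqref{Rbound} bound the first two derivatives of $\xi\mapsto R_c^{y,0}(c+\xi,c)$ by $e^{Cm^{3/2}+C|\xi|^{3/2}}w(c)$. Since $P_\epsilon R_c^{\epsilon,0}=R_c$, Taylor's formula gives
\begin{equation}\label{shorttime}
|R_c^{\epsilon,0}(c+\xi,c)-R_c(c+\xi,c)|\leq\epsilon\,e^{Cm^{3/2}+C|\xi|^{3/2}}w(c)\,.
\end{equation}
Take $\xi=\epsilon^{1/2}g(1)$, expand $R_c(c+\xi,c)$ to first order in $\xi$, and integrate against $F(c)\,dc$. We find
$$D^\epsilon(g)=\alpha+\beta'\epsilon^{1/2}g(1)+O(\delta^2)\,,$$
where $\alpha=\int F(c)R_c(c,c)\,dc$ and $\beta'=\int F(c)\,\partial_uR_c(u,c)|_{u=c}\,dc$ are bounded by $C$. The same estimate holds when $\delta>1$, because $D^\epsilon\leq C$ by Theorem \ref{main}.

Integrating against $\W$ and letting $\epsilon\downarrow0$ gives $\alpha=1$. Integrating against $g(1)\W(dg)$ gives $\E\Delta^\rb(\epsilon)=2\beta'\epsilon+O(\epsilon^{3/2})$, so $\beta$ exists and equals $\beta'$. This proves \eqref{expansion}. The last assertion follows because $\frac12\int|g(1)|\,d\W=\pi^{-1/2}$. \eop

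\section{Checking the Resolvent Bound}\label{check}

We first add a distant narrow wedge to a compactly supported profile. The FKG inequality then bounds a Laplace transform of the resolvent kernel. Until the end of the proof of Lemma \ref{laplace}, $\rb$ is supported in $[-r,r]$ with $r\geq A$, the number $c$ is fixed, and constants may depend on $\rb,r,c$.

For $\sigma\geq1$ and $\lambda\geq4r$, set
$$x=\sigma+\lambda\,,\qquad a=x^2+c-\sigma^2\,,\qquad q=\frac{e^{-4\sigma^3/3}}{16\pi\sigma^3}\,.$$
Let $\rb_*$ be the narrow wedge at $x$ with height $a$, and let $\tilde\rb=\max\{\rb,\rb_*\}$. Then $h^{\tilde\rb}=\max\{h^\rb,h^{\rb_*}\}$. Stars and tildes mark the objects belonging to these two profiles. By \eqref{group} and \eqref{kernel},
\begin{align}
K_*(u,v)&=\int_{-\infty}^aS_x(z-u)S_{-x}(z-v)\,dz\nonumber\\
&=e^{x(u-v)}\int_0^\infty\Ai(\sigma^2+u-c+s)\Ai(\sigma^2+v-c+s)\,ds\,.\label{Kstar}
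\end{align}
By \eqref{contour}, $|\Ai(\sigma^2+t)|\leq(4\pi\sigma)^{-1/2}e^{-2\sigma^3/3-\sigma t}$ for all real $t$. By the usual Airy asymptotics, the two sides are equivalent as $\sigma\to\infty$, locally uniformly in $t$. Therefore
\begin{equation}\label{starbound}
|K_*(u,v)|\leq2\sigma q\,e^{\lambda(u-c)-(2\sigma+\lambda)(v-c)}\qquad(u,v\in\R)\,,
\end{equation}
and the ratio of $K_*$ to the right side tends to $1$ as $\sigma\to\infty$, locally uniformly in $(u,v)$. In particular $\tr\chi K_*\chi\sim q$.

\begin{lem}\label{wedge}
For $u,v\geq c$, let $M(u,v):=K_*(u,v)-\int_{-\infty}^cR_c(u,z)K_*(z,v)\,dz$. Then, with constants independent of $\sigma$ and $\lambda$,
\begin{gather}
\chi(\tilde K-K)\chi=(I-\chi K\chi)M\,,\label{Mid}\\
|M(u,v)-K_*(u,v)|\leq C\sigma q\lambda^{-1}e^{-(2\sigma+\lambda)(v-c)}\,,\label{Mbound}\\
\P\big(h^{\rb_*}(0)>c\,\big|\,h^\rb(0)\leq c\big)=\tr M+O(q^2)\,.\label{Mtrace}
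\end{gather}
\end{lem}

\pf We omit the subscript $0$ from the kernels $T$, and write $\tau=\tau^+$. Fix $v$ and let $\phi(z)=\1_{z\leq a}S_{-x}(z-v)$. Since $\tau\leq r<x$ whenever $\tau$ is finite, the strong Markov property gives
$$(\tilde T^+-T^+)(z,v)=\E_z[\phi(B(x));\tau=\infty]=P_x\phi(z)-\E_z[P_{x-\tau}\phi(B(\tau));\tau<\infty]\,.$$
By \eqref{group}, $P_{x-t}\phi(z)=\int S_{-t}(z-u)K_*(u,v)\,du$ for $0\leq t\leq r$. Thus $\tilde T^+-T^+=(T^0-T^+)K_*$, while $\tilde T^-=T^-$. Also $(T^0)^*P_x\phi=K_*(\cdot,v)$. Substituting in \eqref{kernel},
$$\tilde K-K=(T^0-T^-)^*\big[(T^0-T^+)K_*\big]=K_*-KK_*\,.$$
The integrals forming $KK_*$ converge absolutely by Lemma \ref{bounds}(a),(c) and \eqref{starbound}, because $\lambda>3r$. Split the integration in $KK_*$ at $c$, and use $\chi K=(I-\chi K\chi)\chi R_c$. This gives \eqref{Mid}.

The identity $R_c=K+R_c\chi K$ and Lemma \ref{bounds} show that $|R_c(u,z)|\leq Ce^{3r(c-z)}$ for $z\leq c\leq u$. With \eqref{starbound}, this yields \eqref{Mbound}.

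By \eqref{Mid}, $M$ is trace class and $\tilde F(c)/F(c)=\det(I-M)$. Moreover $|M|$ is at most a constant times the right side of \eqref{starbound}. Hadamard's inequality gives $\det(I-M)=1-\tr M+O(q^2)$, which is \eqref{Mtrace}. \eop

\begin{lem}\label{laplace}
For every $\lambda\geq4r$,
$$0\leq\int_0^\infty R_c(c,c-s)\,e^{-\lambda s}\,ds\leq1\,.$$
\end{lem}

\pf Call the integral $\mathcal I$, and let $\sigma\to\infty$ with $\lambda$ fixed. Substitute $v=c+t/(2\sigma)$ in $\tr M=\int_c^\infty M(v,v)\,dv$. Dominated convergence, based on \eqref{starbound}, gives $\tr M=q(1-\mathcal I+o(1))$. By (F3), the left side of \eqref{Mtrace} lies between $0$ and $\P(h^{\rb_*}(0)>c)=q(1+o(1))$. Hence $0\leq1-\mathcal I\leq1$. \eop

For the Airy kernel, transforms of this kind occur in the study of growth with external sources \cite{BR}. What we need is that the bound holds for every profile, however small $F(c)$ is. The next lemma converts it into a pointwise estimate.

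\begin{lem}\label{continuation}
Let $Q,r\geq1$, and let $\phi$ be an entire function such that
$$|\phi(\zeta)|\leq Qe^{C_1|\zeta|^{3/2}}\ \ (\zeta\in\mathbb C)\,,\qquad|\phi(-s)|\leq Qe^{3rs}\ \ (s\geq0)\,,$$
and $|\int_0^\infty\phi(-s)e^{-\lambda s}ds|\leq1$ for all $\lambda\geq6r$. There are a universal $\gamma\in(0,1)$ and $\kappa=\kappa(C_1)>0$ such that
$$|\phi(\zeta)|\leq15r\,e^{12r|\zeta|}\big(Q^{1-\gamma}+Qe^{-\gamma\kappa r^3}\big)\qquad\mbox{for }|\zeta|\leq\kappa r^2\,.$$
\end{lem}

\pf Write $\phi(-s)=\sum_ka_ks^k/k!$ and $C_2=e^{C_1}$. Cauchy's estimate on the circle of radius $k^{2/3}$ gives $|a_k|/k!\leq Q(C_2k^{-2/3})^k$ for $k\geq1$. Set
$$d=\lceil(3r/C_2)^3\rceil\,,\qquad s_0=d^{2/3}/(eC_2)\,,$$
and choose $\kappa$ so that $d\geq\kappa r^3$ and $s_0\geq\kappa r^2$. Then $|a_k|\leq Q(3r)^k$ for $k<d$.

Let $\phi_d$ be the Taylor polynomial of $\phi$ formed by the terms with $k<d$. For $|\zeta|\leq s_0$ we have $|\phi(\zeta)-\phi_d(\zeta)|\leq2Qe^{-d}$. For $s\geq s_0$, both $|\phi(-s)|$ and $|\phi_d(-s)|$ are at most $Qe^{3rs}$. Comparing the two Laplace transforms,
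$$\Big|\sum_{k<d}a_k\lambda^{-k-1}\Big|\leq1+Qe^{-\kappa r^3}\qquad(\lambda\geq6r)\,.$$
So the polynomial $\Pi(z)=\sum_{k<d}a_k(z/6r)^{k+1}$ is bounded by $1+Qe^{-\kappa r^3}$ on $[0,1]$. It is bounded by $Q$ on the unit disc.

In the disc slit along $[0,1]$, the harmonic measure of the slit is at least a universal $\gamma\in(0,1)$ at all points with $|z|\leq1/2$. The two-constants theorem gives
$$|\Pi(z)|\leq G:=Q^{1-\gamma}+Qe^{-\gamma\kappa r^3}\qquad(|z|\leq1/2)\,.$$
Hence $|a_k|\leq G(12r)^{k+1}$ for $k<d$, and $|\phi_d(\zeta)|\leq12rGe^{12r|\zeta|}$. The remainder $2Qe^{-d}$ is at most $2G$. \eop

\noindent{\bf Proof of Proposition \ref{resolvent}.\,}
Constants again depend only on $A$ and $\theta$. Fix $m\geq1$; we prove the bound for all $c\geq-m$. Suppose first that $\rb$ is supported in $[-r,r]$, where $r=k\sqrt m$ and $k\geq A$ is large. The constants below do not depend on $k$ or $m$.

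By Lemma \ref{bounds}(a), there is $\ell=\ell(A,\theta)\geq1$ such that
\begin{equation}\label{tail}
\int_{\ell m}^\infty\sup_{u\geq-m}|K(u,v)|\,dv\leq\frac12\,.
\end{equation}
Put $N:=1+\int_c^\infty|R_c(c,v)|\,dv$, which is finite because $I-\chi K\chi$ is invertible. From $R_c=K+R_c\chi K$ we get
\begin{equation}\label{selfbound}
|R_c(c,v)|\leq N\sup_{u\geq c}|K(u,v)|\qquad(v\in\mathbb C)\,.
\end{equation}
If $c\geq\ell m$, then \eqref{tail} and \eqref{selfbound} give $N\leq2$.

If $-m\leq c<\ell m$, consider $\phi(\zeta)=R_c(c,c+\zeta)$. By \eqref{selfbound}, \eqref{wshift}, Lemma \ref{bounds}(a),(c) and Lemma \ref{laplace}, it satisfies the hypotheses of Lemma \ref{continuation}, with $C_1=C$ and $Q=Ne^{Ckm^{3/2}}$. For large $k$ we have $(\ell+1)m\leq\kappa r^2$, so that lemma bounds $R_c(c,v)$ on $[c,\ell m]$. On $[\ell m,\infty)$ we use \eqref{tail} and \eqref{selfbound}. Integrating in $v$,
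$$N\leq1+\frac N2+e^{Ckm^{3/2}}\Big(N^{1-\gamma}+Ne^{-\kappa k^3m^{3/2}}\Big)\,.$$
For large $k$ we have $e^{(Ck-\kappa k^3)m^{3/2}}\leq1/4$. Then $N^\gamma\leq8e^{Ckm^{3/2}}$, and so $N\leq e^{Ckm^{3/2}}$ with a larger $C$.

Returning to \eqref{selfbound}, we obtain
$$|R_c(c,v)|\leq\exp\big(Ckm^{3/2}-\kappa c_+^{3/2}\big)\qquad(c,v\geq-m)\,.$$
Reflecting the profile gives the same bound for $R_c(v,c)$. The resolvent identity $R_c-R_{c'}=R_c\1_{(c,c']}R_{c'}$, for $c<c'$, gives $\partial_cR_c(u,v)=-R_c(u,c)R_c(c,v)$. Since $R_c\to K$ as $c\to\infty$,
$$R_c(u,v)=K(u,v)+\int_c^\infty R_s(u,s)R_s(s,v)\,ds\,.$$
Thus $|R_c(u,v)|\leq e^{Ckm^{3/2}}$ for $c,u,v\geq-m$. Inserting this in $R_c=K+K\chi K+K\chi R_c\chi K$ gives $|R_c(u,v)|\leq e^{Ckm^{3/2}}w(u)w(v)$. Therefore
\begin{equation}\label{compact}
\|(I-\chi K\chi)^{-1}\|=\|I+\chi R_c\chi\|\leq e^{Ckm^{3/2}}\,.
\end{equation}

For a general $\rb$, apply \eqref{compact} to its truncation at $r=k\sqrt m$. By Lemma \ref{bounds}(b),
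$$\|\chi(K-K^{(r)}_{0,0})\chi\|\leq e^{(C-\kappa k^3)m^{3/2}}\,.$$
Fix $k=k(A,\theta)$ so large that the product of these two bounds is at most $1/2$ for all $m\geq1$. A Neumann series finishes the proof. \eop

\section{Brownian Comparison for Fast Growing Profiles}

The constant $3/4$ entered through \eqref{square}. It also occurs as a restriction on parabolic barriers in the kernel estimates of \cite{QR2}. We now show that it is the true threshold for boundedness of the density.

\begin{lem}\label{lower}
Under Assumption \ref{growth}, for every $d\geq0$ we have $R_c(c+d,c)\geq0$ and
$$\sup_gD_{[0,1]}(g)\geq\int_\R F(c)\,R_c(c+d,c)\,dc\,.$$
\end{lem}

\pf For $\epsilon\leq1$, the density $D_{[0,\epsilon]}$ is continuous and is a conditional expectation of $D_{[0,1]}$. Hence $\sup D_{[0,\epsilon]}\leq\sup D_{[0,1]}$. Take $g(y)=dy/\epsilon$ on $[0,\epsilon]$, so that $c+g$ has its minimum at $0$. By \eqref{detbound} and \eqref{mass}, the sum of the terms $n\geq1$ in \eqref{series} tends to $0$ with $\epsilon$. By \eqref{shorttime}, it follows that $\rho_{[0,\epsilon]}(c+g)\to F(c)R_c(c+d,c)$. Since $\rho_{[0,\epsilon]}\geq0$, the limit is nonnegative, and Fatou's lemma gives the inequality. \eop

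\noindent{\bf Proof of Theorem \ref{sharp}.\,}
In (a) we may assume that $3/4<\theta<1$. Put
$$a(x)=\theta x^2\,,\ \ \Psi_n(t)=nt\ \mbox{ in case (a)}\,,\qquad a(x)=x^2-x^{5/4}\,,\ \ \Psi_n(t)=nt^{1/n}\ \mbox{ in case (b)}\,.$$
Let $\rb$ have compact support, and form $\tilde\rb$ by adding a narrow wedge at $x$ with height $a(x)$. We claim that, for each $n\geq1$ and all large $x$, there is a Borel set $E$ such that
\begin{equation}\label{witness}
\P(\Delta^{\tilde\rb}|_{[0,1]}\in E)>\Psi_n(\W(E))\,.
\end{equation}

\noindent{\bf Case (a).\,} Fix $c$. In the notation of Lemma \ref{wedge}, $\sigma^2=(1-\theta)x^2+c$ and $\lambda=x-\sigma$, and both $\sigma$ and $\lambda$ tend to infinity with $x$. By \eqref{Mid}, the bounded function $\psi=\tilde R_c(\cdot,c)$ on $[c,\infty)$ solves
$$\psi=R_c(\cdot,c)+M(\cdot,c)+M\psi\,.$$
Use the norm $\sup_{u\geq c}e^{-\lambda(u-c)}|\psi(u)|$. By \eqref{starbound} and \eqref{Mbound}, the first two terms on the right have norm $O(1)$, and the operator $M$ has norm $O(q)$. So $|\psi(v)|\leq Ce^{\lambda(v-c)}$ for large $x$.

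Since $\Ai$ is positive and decreasing on $[0,\infty)$, \eqref{Kstar} gives $0\leq K_*(u,v)\leq K_*(u,c)e^{-x(v-c)}$ for $u,v\geq c$. Insert this bound and \eqref{Mbound} in the equation for $\psi$. Uniformly in $u\geq c$,
$$\psi(u)=K_*(u,c)\big(1+O(1/\sigma)\big)+O(1)\,.$$
By \eqref{Kstar} and the Airy asymptotics,
$$\log K_*(c+\theta x^2,c)=\Big(\theta-\frac23-\frac23(1-\theta)^{3/2}\Big)x^3+O(x)\,.$$
The coefficient of $x^3$ is strictly increasing in $\theta$ and vanishes at $\theta=3/4$. Thus $\tilde R_c(c+\theta x^2,c)\to\infty$ for every $c$, while $\tilde F(c)\to F(c)>0$. Apply Lemma \ref{lower} to the compactly supported profile $\tilde\rb$, with $d=\theta x^2$. Fatou's lemma gives $\sup\tilde D_{[0,1]}\to\infty$. For large $x$, the nonempty open set $E=\{\tilde D_{[0,1]}>n\}$ satisfies \eqref{witness}.

\medskip
\noindent{\bf Case (b).\,} Take $c=0$, so that $\sigma=x^{5/8}$ and $\lambda=x-\sigma\to\infty$. By \eqref{Mbound}, $\tr M\sim q$. Then \eqref{Mtrace} gives
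$$\P\big(h^\rb(0)\leq0<h^{\rb_*}(0)\big)\sim F(0)\,q=\exp\big(-(\tfrac43+o(1))x^{15/8}\big)\,.$$
On this event $\Delta^{\tilde\rb}(1)\geq\Delta^{\rb_*}(1)$. By stationarity of the Airy$_2$ process, $\Delta^{\rb_*}(1)$ has the law of $2x+\cS(0,1)-\cS(0,0)$. Theorem \ref{main}, applied to the narrow wedge at $0$, gives $\P(\Delta^{\rb_*}(1)<x)\leq Ce^{-x^2/4}$. So for $E=\{g(1)\geq x\}$ and large $x$, the left side of \eqref{witness} is at least $e^{-2x^{15/8}}$. Since $\W(E)\leq e^{-x^2/4}$, the claim follows.

\medskip
\noindent{\bf Construction of the profile.\,} In both cases, (F1) shows that $\max_{[0,1]}h^{\rb_*}\to-\infty$ almost surely as $x\to\infty$. Hence the probability that $h^{\tilde\rb}$ and $h^\rb$ differ on $[0,1]$ tends to $0$.

Let $\rb_0$ be the narrow wedge at $0$ with height $0$. Obtain $\rb_n$ from $\rb_{n-1}$ by adding a wedge at $x_n\geq n$ with height $a(x_n)$. Choose $x_n$ so large that \eqref{witness} holds for some set $E_n$, and let $\eta_n>0$ be the difference between its two sides. For $n\geq2$, require also that
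$$\P\big(h^{\rb_n}|_{[0,1]}\neq h^{\rb_{n-1}}|_{[0,1]}\big)\leq2^{-n}\min_{1\leq j<n}\eta_j\,.$$
The profile $\rb=\sup_n\rb_n$ satisfies the stated growth bound. Almost surely $h^\rb=h^{\rb_n}$ on $[0,1]$ for all large $n$, so $\Delta^\rb|_{[0,1]}$ has a density. The probability that $h^\rb$ and $h^{\rb_n}$ differ on $[0,1]$ is less than $\eta_n$. Hence
$$\P(\Delta^\rb|_{[0,1]}\in E_n)>\Psi_n(\W(E_n))\qquad\mbox{for all }n\geq1\,.$$
In case (a) this rules out a bounded density. In case (b), a density in $L^p$ with $p>1$ would bound the left side by $C\,\W(E_n)^{1-1/p}$, which is impossible for large $n$. \eop

\end{document}
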